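\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\MM}{\operatorname{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tp}{^{\mathsf t}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
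\newcommand{\fJ}{\mathfrak J}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fv}{\mathfrak v}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sz}{\mathsf z}

\title{Sums of three unimodular matrices via a Weyl inequality for $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We bound linear exponential sums over the matrices of $\SL_n(\Z)$ in a large box. For generic phases the exponent that we save grows quadratically in $n$. The bound comes from writing a matrix as a product of two matrices of square-root size and separating the product into its rank one pieces. We deduce the Hardy--Littlewood asymptotic formula, with a power saving, for linear equations in $s>2n/(n-2)$ unimodular matrices. For $n\geq7$ this counts the representations of an integer matrix as a sum of three elements of $\SL_n(\Z)$, the solutions of the unit equation, and the three-term arithmetic progressions in $\SL_n(\Z)$.
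\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Spectral and ergodic methods are very effective at counting integer points on homogeneous varieties \cite{DRS,EM,GN,NS}. The basic example is the group $\Gamma=\SL_n(\Z)$. If $|M|$ denotes the largest absolute value of an entry of $M$, then the set
\[
\Gamma_T:=\{\gamma\in\Gamma:\ |\gamma|\leq T\}
\]
has size asymptotic to a constant times $T^{n^2-n}$. Much less is understood about the way in which $\Gamma$ sits inside the additive group $\MM_n(\Z)$, and this is our subject.

The first question of this kind is to count the solutions of the unit equation
\begin{equation}\label{eq:unit}
\gamma_1+\gamma_2=\gamma_3,\qquad \gamma_1,\gamma_2,\gamma_3\in\Gamma_T.
\end{equation}
The trivial bound is $O(T^{2n^2-2n})$ and the expected order of magnitude is $T^{2n^2-3n}$. The natural action of $\SL_n\times\SL_n$ on the solutions preserves the binary form $\det(x\gamma_1+y\gamma_2)$, so it is not transitive when $n\geq 3$. Birch's theorem \cite{Birch} does not apply for any $n$, since the singular locus of the determinant has codimension $4$. To our knowledge, no asymptotic formula for \eqref{eq:unit} was known for any $n\geq3$. We prove one for all $n\geq7$.

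The set $\Gamma_T$ has density about $T^{-n}$ in its box. To treat \eqref{eq:unit} by the circle method we therefore need to save more than $T^n$ in the sums
\[
S(\xi):=\sum_{\gamma\in\Gamma_T}e(\tr\xi\gamma),\qquad S_w(\xi):=\sum_{\gamma\in\Gamma}w(\gamma/T)e(\tr\xi\gamma)
\]
for typical $\xi$ in the torus $\TT:=\MM_n(\R/\Z)$. We measure the Diophantine quality of $\xi$ as follows, writing $\|\cdot\|$ for the distance to the nearest integer point in the norm $|\cdot|$.

\begin{definition}[Bohr density]
For $\xi\in\TT$ let
\[
\rho(\xi):=T^{-n/2}\,\#\{x\in\Z^n:\ |x|\leq T^{1/2},\ \|\xi x\|\leq T^{-1/2}\}.
\]
\end{definition}

We always have $T^{-n/2}\leq\rho(\xi)\ll1$. The following estimate underlies all of our results.

\begin{theorem}[Weyl inequality]\label{thm:weyl}
Let $n\geq3$ and let $w$ be a smooth compactly supported function on $\MM_n(\R)$. Then for all $T\geq2$ and $\xi\in\TT$ we have
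\[
S_w(\xi)\ll_{n,w}T^{n^2-n}\rho(\xi)^{(n-2)/2}(\log T)^2.
\]
\end{theorem}

For typical $\xi$ we have $\rho(\xi)\asymp T^{-n/2}$, and the saving is $T^{n(n-2)/4}$. The bound also applies to frequencies that are close to rational in some directions only. There are many such frequencies, and the dependence on $\rho(\xi)$ over its whole range is needed below.

\subsection{Applications}
We begin with the moments of $S$.

\begin{theorem}\label{thm:moments}
Let $n\geq3$, $p\geq2$ and $\eps>0$. Then
\[
\int_\TT|S(\xi)|^p\dd\xi\ll T^{p(n^2-n)-n^2+\eps}\bigl(1+T^{n-(p-2)n(n-2)/4}\bigr).
\]
\end{theorem}

For $p\geq2n/(n-2)$ this is sharp up to $T^\eps$, as is seen from a neighbourhood of $\xi=0$.

Next, fix non-zero integers $c_1,\dots,c_s$, and for $H\in\MM_n(\Z)$ let
\[
\mathcal N(H,T):=\#\{(\gamma_1,\dots,\gamma_s)\in\Gamma_T^s:\ c_1\gamma_1+\dots+c_s\gamma_s=H\}.
\]
Let $\mu$ be the Leray measure on the hypersurface $\det x=0$ in $\MM_n(\R)$, divided by $\zeta(2)\cdots\zeta(n)$ (see Section \ref{sec:counting}). For $\alpha\in\MM_n(\Q/\Z)$ of order $q$ and for $\beta\in\MM_n(\R)$ put
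\[
\fg(\alpha):=\frac1{\#\SL_n(\Z/q\Z)}\sum_{\gamma\in\SL_n(\Z/q\Z)}e(\tr\alpha\gamma),\qquad \fv(\beta):=\int_{|x|\leq1}e(\tr\beta x)\dd\mu(x).
\]
The singular series and the singular integral are
\[
\fS(H):=\sum_{\alpha}e(-\tr\alpha H)\prod_{i=1}^s\fg(c_i\alpha),\qquad \fJ(h):=\int_{\MM_n(\R)}e(-\tr\beta h)\prod_{i=1}^s\fv(c_i\beta)\dd\beta.
\]

\begin{theorem}[Linear equations in unimodular matrices]\label{thm:linear}
Let $n\geq3$ and $s>2n/(n-2)$. Then $\fS$ and $\fJ$ converge absolutely, and there is $\delta>0$ such that, uniformly in $H\in\MM_n(\Z)$,
\[
\mathcal N(H,T)=T^{s(n^2-n)-n^2}\bigl(\fS(H)\fJ(H/T)+O(T^{-\delta})\bigr).
\]
If all $c_i\in\{\pm1\}$, then $\fS(H)\asymp1$ uniformly in $H$, and the continuous function $\fJ$ is positive on $|h|<2$.
\end{theorem}

Thus seven summands suffice for $n=3$, five for $n=4$, four for $n=5,6$, and three for all $n\geq7$. The last case gives an analogue of the three primes theorem.

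\begin{corollary}\label{cor:three}
Let $n\geq7$ and $\theta>1/2$. Every $H\in\MM_n(\Z)$ with $|H|$ sufficiently large is a sum of three matrices in $\SL_n(\Z)$ whose entries are at most $\theta|H|$ in absolute value. The number of such representations is $\asymp_{n,\theta}|H|^{2n^2-3n}$.
\end{corollary}

For homogeneous equations we obtain the following.

\begin{corollary}\label{cor:homogeneous}
For $n\geq7$, each of the equations $\gamma_1+\gamma_2=\gamma_3$ and $\gamma_1+\gamma_2=2\gamma_3$ has
\[
(C+O(T^{-\delta}))\,T^{2n^2-3n}
\]
solutions in $\Gamma_T$. For $n\geq5$, the equation $\gamma_1+\gamma_2=\gamma_3+\gamma_4$ has $(C+O(T^{-\delta}))\,T^{3n^2-4n}$ solutions in $\Gamma_T$, and $\#(\Gamma_T+\Gamma_T)\asymp T^{n^2}$. Here $C,\delta>0$ depend on $n$ and on the equation.
\end{corollary}

\subsection{Proof sketch of Theorem \ref{thm:weyl}}
Like Bourgain and Kontorovich \cite{BK1,BK2}, we use the group law to create a bilinear form. A typical $\gamma\in\Gamma_T$ is a product $XY$ with $X,Y\in\Gamma$ of size about $T^{1/2}$, in essentially one way. If $x_k$ are the columns of $X$ and $y_k$ are the rows of $Y$, then
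\[
e(\tr\xi XY)=\prod_{k=1}^ne(y_k\xi x_k).
\]
The normalised operator norm of the kernel $e(y\xi x)$ is $O(\rho^{1/2})$. If $X$ and $Y$ ran over full boxes, then we would get the factor $\rho^{n/2}$. However, extending the sums to the full boxes costs $T^{n/2}$, which is too much unless $\rho$ is small.

We extend only $n-1$ of the columns and rows, which are essentially unconstrained. The determinant condition nearly determines the remaining column and row. We regard their factor as a Schur multiplier and show that its norm is $O(\rho^{-1/2})$. This leads to $\rho^{(n-1)/2}\rho^{-1/2}=\rho^{(n-2)/2}$.

The matrices that have no balanced factorisation form a small set, but this set is far larger than the bound that we want. We factor them with columns of size $\lambda_kT^{1/2}$ and rows of size $\lambda_k^{-1}T^{1/2}$, where $\lambda_1\leq\dots\leq\lambda_n$. With $N=\prod_{i<j}\lambda_j/\lambda_i$, the bilinear estimate then loses a factor $N^{1-1/n}$. On the other hand, such a matrix has about $N$ factorisations of this shape. By averaging over them smoothly we gain a factor $N$, and the sum over all shapes converges.

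\subsection{Sketch of applications}
The set where $\rho(\xi)\asymp1/K$ is too large to be handled by Theorem \ref{thm:weyl} and a bound for its measure. We estimate the mean square of $S_w$ on it instead. On this set there is an integer vector $x\neq0$ with $|x|\ll K^{1/n}$ for which $\xi x$ or $\xi\tp x$ is very close to an integer vector. The mean square is therefore controlled by the number of pairs of unimodular matrices whose difference has rank at most one. It turns out to exceed the contribution of the origin by a factor $O(K^2\log T)$. Comparing this with the saving $K^{(p-2)(n-2)/2}$ from Theorem \ref{thm:weyl} gives the exponent $p=2n/(n-2)$. After this, only very short major arcs remain.

\subsection{Comparison to the literature}
Without a restriction on size, writing a matrix as a sum of a few units is a classical algebraic problem, see Henriksen \cite{Henriksen}. We use a construction of this kind to show that $\fS(H)>0$. Recent work on matrices of bounded height treats, among other questions, characteristic polynomials and multiplicative dependence \cite{HOS}, factorisations \cite{BKOSW}, norms of elements of $\SL_2(\Z)$ \cite{SX}, and quadratic equations over quaternion orders \cite{Arala}.

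Fourier decay for random products of integer matrices was proved by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and by He and de Saxc\'e \cite{HdS}. These results apply to far more general groups. They concern random walk measures and save an unspecified small power, whereas a ternary problem requires a large explicit saving. The estimates in \cite{BK1,BK2} concern subgroups and subsemigroups of $\SL_2(\Z)$ and a single linear form.

\subsection{Further developments}
We do not obtain an asymptotic formula for \eqref{eq:unit} when $3\leq n\leq6$. In this range Theorem \ref{thm:moments} gives the upper bound $T^{2n^2-3n+n(6-n)/4+\eps}$, which has the expected exponent for $n=6$. By Parseval's identity and H\"older's inequality, the $p$-th moment cannot be $O(T^{p(n^2-n)-n^2+\eps})$ for all $\eps>0$ when $p<2n/(n-1)$. It would be interesting to know whether this is the true threshold.

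\subsection{Notations and structure of the paper}
We write $e(t)=e^{2\pi it}$ and $G=\SL_n(\R)$, and we denote the transpose by $M\tp$ and the Euclidean norm by $|\cdot|_2$. We assume throughout that $n\geq3$ and that $T$ is large. Implied constants may depend on $n,w,p,s,c_i$ and $\eps$. The major arcs are
\[
\fM(R):=\{\alpha+\beta/T:\ \alpha\in\MM_n(\Q/\Z)\text{ has order at most }R,\ |\beta|\leq R\}\subseteq\TT.
\]

Sections \ref{sec:counting} and \ref{sec:lattice} contain the counting lemmas and the geometry of numbers that we need. In Section \ref{sec:factor} we construct the bilinear forms, and in Section \ref{sec:bilinear} we estimate them and prove Theorem \ref{thm:weyl}. Theorem \ref{thm:moments} is proved in Section \ref{sec:moments}. The major arcs are evaluated in Section \ref{sec:major}, and the remaining results are proved in Section \ref{sec:linear}.

\section{Counting in the group $G=\SL_n(\R)$}\label{sec:counting}
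\subsection{Measures}
For $t\in\R$ let $\mu_t$ be the Leray measure $|\mathrm dx/\mathrm d(\det x)|$ on the smooth part of the hypersurface $\det x=t$, divided by $\zeta(2)\cdots\zeta(n)$. Thus $\mu=\mu_0$, and $\mu_1$ is the Haar measure on $G$ for which $\Gamma$ has covolume one \cite{Siegel}. Write $x=(U;v)$, where $U$ consists of the first $n-1$ rows. Then $\det x=v\cdot u$ for the vector of cofactors $u=u(U)$, and
\begin{equation}\label{eq:leray}
\mu_t(F)=\frac1{\zeta(2)\cdots\zeta(n)}\int\frac1{|u|_2}\int_{v\cdot u=t}F(U;v)\dd v\dd U,
\end{equation}
where $\mathrm dv$ is the Euclidean measure on the hyperplane.

The length $|u|_2$ is the product over $j\leq n-1$ of the distance from the $j$-th row to the span of the earlier rows. Each of these spans has codimension at least two, so $|u|_2^{-3/2}$ is locally integrable in $U$. By \eqref{eq:leray} and scaling, for every $R>0$,
\begin{equation}\label{eq:volume}
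\mu_1(|x|\leq R)\ll R^{n^2-n},\qquad \mu(|x|\leq R)=R^{n^2-n}\mu(|x|\leq1)<\infty.
\end{equation}
Suppose that $F$ is $L$-Lipschitz, bounded by $1$, and supported on $|x|\leq2$. Replacing $t$ by $0$ changes the inner integral in \eqref{eq:leray} by $O(\min\{1,L|t|/|u|_2\})$, and hence
\begin{equation}\label{eq:holder}
\mu_t(F)-\mu(F)\ll(L|t|)^{1/2}.
\end{equation}

\subsection{Pairs of matrices}
\begin{lemma}\label{le:ellipsoid}
For every positive definite matrix $\Sigma$ we have
\[
\#\{\gamma\in\Gamma:\ \tr(\gamma\Sigma\gamma\tp)\leq1\}\ll(\det\Sigma)^{-(n-1)/2}.
\]
\end{lemma}
\begin{proof}
Fix a compact neighbourhood $\mathcal O$ of the identity for which the sets $\mathcal O\gamma$ with $\gamma\in\Gamma$ are disjoint. If $\gamma$ is counted, then $\tr(g\Sigma g\tp)\ll1$ for $g\in\mathcal O\gamma$. By right invariance, the measure of the set of all $g\in G$ satisfying this inequality is unchanged if we replace $\Sigma$ by $(\det\Sigma)^{1/n}I$. Now apply \eqref{eq:volume} with $R\asymp(\det\Sigma)^{-1/(2n)}$.
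\end{proof}

\begin{lemma}\label{le:column}
Let $1\leq A_1,\dots,A_n\leq T^2$, and let $\cX$ be the set of $X\in\Gamma$ whose columns satisfy $|x_k|\leq A_k$. For each $j$, the number of pairs $(X,X')\in\cX^2$ that agree outside the $j$-th column is
\[
\ll(A_1\cdots A_n)^{n-1}(\log T)\prod_{k}\max\{1,A_j/A_k\}.
\]
\end{lemma}
\begin{proof}
Write $x_j'-x_j=Xz$. Then $z\in\Z^n$ and $|z|\leq T^{O(1)}$, and $\det X'=\det X$ gives $z_j=0$. For fixed $z$ we have $\tr(X\Sigma X\tp)\ll1$, where
\[
\Sigma=\diag(A_k^{-2})+A_j^{-2}zz\tp,\qquad \det\Sigma=(A_1\cdots A_n)^{-2}\Bigl(1+\sum_k(z_kA_k/A_j)^2\Bigr).
\]
For $R\geq1$ there are $\ll R^{n-1}\prod_k\max\{1,A_j/A_k\}$ vectors $z$ with $z_j=0$ and $\max_k|z_k|A_k/A_j\leq R$. We apply Lemma \ref{le:ellipsoid} and sum over $O(\log T)$ dyadic values of $R$.
\end{proof}

\begin{lemma}\label{le:rankone}
Let $x\in\Z^n$ be a non-zero column vector. The number of pairs $(\gamma,d)$, where $d\in\Z^n$ is a row vector and $\gamma,\gamma+xd\in\Gamma_T$, is $O(T^{n^2-n}\log T)$, uniformly in $x$.
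\end{lemma}
\begin{proof}
Put $z=d\gamma^{-1}\in\Z^n$. Then $|z|\leq T^{O(1)}$, and $\det(\gamma+xd)=1+zx$ gives $zx=0$. Since $|z\gamma|=|d|\leq2T$, we have $\tr(\gamma\tp\Sigma\gamma)\ll1$ for $\Sigma=T^{-2}(I+z\tp z)$. By Lemma \ref{le:ellipsoid}, each $z$ arises from $O(T^{n^2-n}(1+|z|)^{1-n})$ matrices $\gamma$. There are $O(R^{n-1})$ vectors $z$ with $zx=0$ and $|z|\leq R$ when $R\geq 1$, and we sum dyadically.
\end{proof}

\section{The lattice attached to a frequency}\label{sec:lattice}
For $\xi\in\TT$ consider the lattice
\[
\Lambda_\xi:=\{(x,T(\xi x-l)):\ x,l\in\Z^n\}\subset\R^{2n}
\]
of covolume $T^n$. Let $\nu_1\leq\dots\leq\nu_{2n}$ be its successive minima for the norm $|\cdot|$, and put
\[
r(A):=A^{-n}\,\#\{v\in\Lambda_\xi:\ |v|\leq A\},
\]
so that $\rho(\xi)=r(T^{1/2})$. This section establishes three properties of $\rho$.

\begin{proposition}\label{prop:lattice}
Let $\xi\in\TT$ and $A,K\geq1$.
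\begin{enumerate}
\item We have $r(A)\ll\rho(\xi)\max\{A/T^{1/2},T^{1/2}/A\}^n$.
\item If $\rho(\xi)\geq1/K$, then $\min\{\nu_1(\xi),\nu_1(\xi\tp)\}\ll K^{1/n}$.
\item If $\rho(\xi)\geq1/K$ and $K\leq T^{1/4}$, then $\xi\in\fM(CK^2)$, where $C$ depends only on $n$.
\end{enumerate}
\end{proposition}

We use Minkowski's second theorem, the standard count of lattice points in a cube, and Mahler's duality theorem (see \cite[Chapter VIII]{CasselsGN} and \cite[Chapter 12]{Davenport}). They give
\begin{equation}\label{eq:gn}
\prod_{i=1}^{2n}\nu_i\asymp T^n,\qquad A^nr(A)\asymp\prod_{i=1}^{2n}\max\{1,A/\nu_i\},\qquad \nu_1(\xi\tp)\,\nu_{2n}(\xi)\asymp T.
\end{equation}
For the last relation, note that $T$ times the dual of $\Lambda_\xi$ is $\{(T(l-\xi\tp y),y):\ y,l\in\Z^n\}$, which is isometric to $\Lambda_{\xi\tp}$.

\begin{proof}[Proof of Proposition \ref{prop:lattice}]
Every non-zero vector of $\Lambda_\xi$ has norm at least $1$. The lattice is generated by the vectors $(0,Te_i)$ and by vectors $(e_i,*)$ of norm at most $T$. Hence $1\leq\nu_i\leq T$. Since $\max\{1,t\}^2=t\max\{t,1/t\}$, we get from \eqref{eq:gn} that
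\[
r(A)\asymp T^{-n/2}\prod_{i=1}^{2n}\max\{A/\nu_i,\nu_i/A\}^{1/2}.
\]
This implies (1). For $A=T^{1/2}$ it reads
\begin{equation}\label{eq:rho}
\rho(\xi)^{-2}\asymp\prod_{i=1}^{2n}\min\{\nu_i,T/\nu_i\}.
\end{equation}
Each factor is at least $\min\{\nu_1,T/\nu_{2n}\}$, so (2) follows from the last relation in \eqref{eq:gn}.

For (3), let $j$ be the number of minima not exceeding $T^{1/2}$. The numbers $P_1=\prod_{i\leq j}\nu_i$ and $P_2=\prod_{i>j}(T/\nu_i)$ are at least $1$. We have $P_1P_2\ll K^2\leq T^{1/2}$ by \eqref{eq:rho}, and $P_1/P_2\asymp T^{j-n}$ by \eqref{eq:gn}. Therefore $j=n$, and there are independent vectors $v_i=(x_i,T(\xi x_i-l_i))\in\Lambda_\xi$, $1\leq i\leq n$, with $\prod_i|v_i|\ll K^2$.

If the $x_i$ were dependent, Cramer's rule would give a non-trivial integer relation $\sum_it_ix_i=0$ with $t_i\ll\prod_{k\neq i}|v_k|$. Then $\sum_it_iv_i$ would be a non-zero vector $(0,Tl)$ with $l\in\Z^n$ and norm $O(K^2)$, which is impossible. So the matrix $X=(x_1,\dots,x_n)$ satisfies $1\leq|\det X|\ll K^2$. The $i$-th column of $\xi X$ is within $|v_i|/T$ of $l_i$, and the $i$-th row of $\adj X$ is $O(\prod_{k\neq i}|v_k|)$. Hence $\|(\det X)\xi\|\ll K^2/T$, which proves (3).
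\end{proof}

\section{Factorisation of unimodular matrices}\label{sec:factor}
Let $\cD$ be the set of matrices $D=\diag(\lambda_1,\dots,\lambda_n)$, where $\lambda_1\leq\dots\leq\lambda_n$ are integer powers of $2$ and $C_0^{-1}\leq\det D\leq C_0$. Here $C_0$ is a sufficiently large constant depending on $n$. Put
\[
N(D):=\prod_{i<j}\lambda_j/\lambda_i.
\]
In this section we reduce a smooth sum over $\Gamma$ to bilinear forms.

\begin{proposition}\label{prop:factor}
Let $w$ be as in Theorem \ref{thm:weyl}. There is $C=C(n,w)$ such that the following holds. Let $\cX_D$ be the set of $X\in\Gamma$ with columns $|x_k|\leq C\lambda_kT^{1/2}$, and let $\cY_D$ be the set of $Y\in\Gamma$ with rows $|y_k|\leq C\lambda_k^{-1}T^{1/2}$. Then, uniformly for all $\Phi:\Gamma\to\C$,
\[
\sum_{\gamma\in\Gamma}w(\gamma/T)\Phi(\gamma)\ll\log T\sum_{D\in\cD}\frac1{N(D)}\sup_{a,b}\Bigl|\sum_{X\in\cX_D}\sum_{Y\in\cY_D}a(X)b(Y)\Phi(XY)\Bigr|,
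\]
where the supremum is over complex coefficients with $|a(X)|,|b(Y)|\leq1$.
\end{proposition}

\subsection{A partition of unity}
Let $\cP$ be the cone of positive definite matrices, and let $\cP_0:=\{P\in\cP:\ 2^{-n-1}<\det P<4\}$. We write $P[U]=U\tp PU$.

\begin{lemma}\label{le:theta}
There is a non-negative $f\in C_c^\infty(\cP)$ such that the $\Gamma$-invariant function
\[
\Theta(P):=\sum_{D\in\cD}\frac1{N(D)}\sum_{U\in\Gamma}f(P[UD^{-1}])
\]
satisfies $\Theta\geq1$ on $\cP_0$. On any compact subset of $\cP$, the function $M\mapsto\Theta(M[D])$ and each of its derivatives are bounded uniformly in $D\in\cD$.
\end{lemma}
\begin{proof}
A Minkowski reduced form has increasing diagonal entries and lies between two constant multiples of its diagonal part \cite[Chapter 12]{CasselsQF}. So for every $P\in\cP_0$ there are $U_0\in\Gamma$ and $D\in\cD$ such that $P[U_0D^{-1}]$ lies in a fixed compact subset of $\cP$. There are at least $N(D)$ upper triangular unipotent matrices $V\in\Gamma$ with $|V_{ij}|\leq\lambda_j/\lambda_i$. For these, $DVD^{-1}$ is unipotent with entries bounded by $1$, so that
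\[
P[U_0VD^{-1}]=\bigl(P[U_0D^{-1}]\bigr)[DVD^{-1}]
\]
also lies in a fixed compact subset of $\cP$. Taking $f\geq1$ on this subset gives $\Theta(P)\geq1$.

Now let $M$ range over a compact set. The terms of $\Theta(M[D])$ are $f(M[g])/N(D')$, where $g=DU(D')^{-1}$ and $D'=\diag(\lambda'_k)\in\cD$. Such a term vanishes unless $|g|\ll1$, that is, $U_{ij}\ll\lambda_j'/\lambda_i$. As $U$ is invertible, for each $k$ it has a non-zero entry $U_{ij}$ with $i\geq k\geq j$. This entry is an integer, whence $\lambda_k\leq\lambda_i\ll\lambda_j'\leq\lambda_k'$. Since $\det D\asymp\det D'$, it follows that $\lambda_k'\asymp\lambda_k$ for all $k$. So there are $O(1)$ choices of $D'$, each with $N(D')\asymp N(D)$, and there are
\[
\ll\prod_{i,j}(1+\lambda_j/\lambda_i)\ll N(D)
\]
choices of $U$. Every derivative of $M\mapsto f(M[g])$ is $O(1)$, and the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:factor}}
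Fix a smooth function $\varphi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $\gamma\in\Gamma$ with $w(\gamma/T)\neq0$ and for $\tau\in2^{\Z}$ put
\[
P_\tau:=T^{-1}\gamma\tp\gamma+\tau I.
\]
As $\tau$ increases, $\det P_\tau$ increases from $T^{-n}$ to infinity. Hence
\[
\sum_{\tau\in2^\Z}\bigl(\varphi(\det P_{2\tau})-\varphi(\det P_\tau)\bigr)=1.
\]
A term can be non-zero only if $\det P_{2\tau}>1$ and $\det P_\tau<2$, and then $2^{-n}<\det P_\tau<2$. In particular $\tau\leq1$. For such $\tau$ we have $\det P_{2\tau}\leq T^{-n}+O(\tau T^{n-1})$, so also $\tau\geq T^{-n}$. Using the definition of $\Theta$ with $U=Y^{-1}$ we obtain
\[
1=\sum_{T^{-n}\leq\tau\leq1}\ \sum_{D\in\cD}\frac1{N(D)}\sum_{Y\in\Gamma}\bigl(\varphi(\det P_{2\tau})-\varphi(\det P_\tau)\bigr)\frac{f(P_\tau[Y^{-1}D^{-1}])}{\Theta(P_\tau)}.
\]

We insert this into the sum over $\gamma$, write $\gamma=XY$, and put
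\[
\sx=T^{-1/2}XD^{-1},\qquad\sy=T^{-1/2}DY,\qquad\sz=\tau^{1/2}Y^{-1}D^{-1},\qquad M=\sx\tp\sx+\sz\tp\sz.
\]
Then $\gamma/T=\sx\sy$ and $P_\tau[Y^{-1}D^{-1}]=M$. If $w(\sx\sy)f(M)\neq0$, then $M$ lies in a compact subset of $\cP$ and $M[\sy]=P_\tau/T$ is bounded, so $\sy$ is bounded. We may therefore insert a fixed smooth cutoff $\chi(\sy)$ of compact support without changing the sum. This gives
\begin{equation}\label{eq:decomposition}
\sum_{\gamma\in\Gamma}w(\gamma/T)\Phi(\gamma)=\sum_{T^{-n}\leq\tau\leq1}\ \sum_{D\in\cD}\frac1{N(D)}\sum_{X,Y\in\Gamma}\Psi_D(\sx,\sy,\sz)\Phi(XY),
\end{equation}
where, with $\Delta=(\det D)^2$,
\[
\Psi_D(\sx,\sy,\sz):=w(\sx\sy)\chi(\sy)\Bigl(\varphi\bigl(\Delta\det(M+\sz\tp\sz)\bigr)-\varphi(\Delta\det M)\Bigr)\frac{f(M)}{\Theta(M[D])}.
\]

Regard $\Psi_D$ as a function of three independent real matrices. The factors $f(M)$ and $\chi(\sy)$ restrict it to a fixed bounded set. The difference in the large bracket vanishes unless $2^{-n}\leq\det(M[D])\leq2$. So by Lemma \ref{le:theta} the function $\Psi_D$ is smooth, and its derivatives are bounded uniformly in $D$.

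By the bound on the support we may restrict \eqref{eq:decomposition} to $X\in\cX_D$ and $Y\in\cY_D$. Fourier inversion in the first variable gives
\[
\Psi_D(\sx,\sy,\sz)=\int_{\MM_n(\R)}e(\tr t\sx)\,\widehat\Psi_D(t,\sy,\sz)\dd t,\qquad\widehat\Psi_D(t,\sy,\sz)\ll(1+|t|)^{-n^2-1}.
\]
For fixed $\tau,D,t$, the first factor in the integrand depends only on $X$ and the second only on $Y$. There are $O(\log T)$ values of $\tau$, so the proposition follows. \qed

\section{A bilinear estimate}\label{sec:bilinear}
We now bound the forms that appear in Proposition \ref{prop:factor}. The frequency $\xi$ is fixed in this section, and all estimates are uniform in it.

\begin{proposition}\label{prop:bilinear}
For $D\in\cD$ and $|a(X)|,|b(Y)|\leq1$ we have
\[
\sum_{X\in\cX_D}\sum_{Y\in\cY_D}a(X)b(Y)e(\tr\xi XY)\ll T^{n^2-n}N(D)^{1-1/n}\rho(\xi)^{(n-2)/2}\log T.
\]
\end{proposition}

The proof requires two facts about a single factor $e(y\xi x)$.

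\begin{lemma}\label{le:kernel}
Let $A,B\geq1$ with $AB\asymp T$. Let $x$ run over integer columns with $|x|\leq A$, and let $y$ run over integer rows with $|y|\leq B$.
\begin{enumerate}
\item The matrix $(e(y\xi x))_{y,x}$ has operator norm $O\bigl((T^nr(A))^{1/2}\bigr)$.
\item We can write $e(y\xi x)=\sum_\iota u_x(\iota)v_y(\iota)$, with $\iota$ in a countable set, where
\[
\sum_\iota|u_x(\iota)|^2\ll1\qquad\text{and}\qquad\sum_\iota|v_y(\iota)|^2\ll r(A)^{-1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For fixed $c,c'>0$ we have
\begin{equation}\label{eq:bohr}
\#\{x\in\Z^n:\ |x|\leq cA,\ \|\xi x\|\leq c'/B\}\asymp A^nr(A).
\end{equation}
Indeed, for each such $x$ there are between $1$ and $O(1)$ vectors $l\in\Z^n$ with $|T(\xi x-l)|\leq c'T/B$. We have $T/B\asymp A$, and by \eqref{eq:gn} a bounded dilation of a cube changes its number of lattice points by a bounded factor.

To prove (1), choose a non-negative Schwartz function $\psi$ that is at least $1$ on $[-1,1]^n$ and whose Fourier transform is supported in that cube. By Poisson summation and \eqref{eq:bohr},
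\[
\sum_{y\in\Z^n}\psi(y/B)\Bigl|\sum_xa_xe(y\xi x)\Bigr|^2\ll B^n\sum_{\|\xi(x-x')\|\leq1/B}|a_xa_{x'}|\ll(AB)^nr(A)\sum_x|a_x|^2.
\]

To prove (2), take a maximal set of integer columns $x^{(1)},\dots,x^{(J)}$ of norm at most $A$ with $\|\xi(x^{(i)}-x^{(j)})\|>1/B$ for $i\neq j$. The translates by these points of the set in \eqref{eq:bohr}, with $c=1$ and $c'=1/2$, are disjoint and lie in $|x|\leq2A$. Hence $J\ll r(A)^{-1}$. By maximality, each $x$ satisfies $\xi x\equiv\xi x^{(j(x))}+\theta_x/B$ modulo $\Z^n$ for some index $j(x)$ and some $|\theta_x|\leq1$. For a multi-index $m\in\Z_{\geq0}^n$ let $\kappa_m=((2\pi)^{m_1+\dots+m_n}/m!)^{1/2}$, so that $\sum_m\kappa_m^2=e^{2\pi n}$. Expanding $e(y\theta_x/B)$ in a power series, we see that
\[
u_x(j,m):=\mathbf 1_{j=j(x)}\,\kappa_m(i\theta_x)^m,\qquad v_y(j,m):=e(y\xi x^{(j)})\,\kappa_m(y/B)^m
\]
have the required properties.
\end{proof}

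\begin{proof}[Proof of Proposition \ref{prop:bilinear}]
Denote the sum by $\mathcal B$. Put $A_k=C\lambda_kT^{1/2}$ and $B_k=C\lambda_k^{-1}T^{1/2}$. We may assume that all of these are at least $1$, since otherwise the sum is empty. Let
\[
r_k:=r(A_k),\qquad L_j:=\prod_k\max\{\lambda_j/\lambda_k,\lambda_k/\lambda_j\},\qquad\text{so that}\quad\prod_jL_j=N(D)^2.
\]

Fix $j$. Let $X^*$ be $X$ without its $j$-th column, and let $Y^*$ be $Y$ without its $j$-th row. Applying Lemma \ref{le:kernel}(2) to $e(y_j\xi x_j)$ we get
\[
\mathcal B=\sum_\iota\sum_{X^*,Y^*}a_\iota(X^*)b_\iota(Y^*)\prod_{k\neq j}e(y_k\xi x_k).
\]
Here $a_\iota(X^*)$ is the sum of $a(X)u_{x_j}(\iota)$ over the $X\in\cX_D$ that extend $X^*$, and $b_\iota(Y^*)$ is the sum of $b(Y)v_{y_j}(\iota)$ over the $Y\in\cY_D$ that extend $Y^*$. The remaining kernel is a tensor product. So Lemma \ref{le:kernel}(1) and the Cauchy--Schwarz inequality in $\iota$ give
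\[
|\mathcal B|^2\ll\prod_{k\neq j}(T^nr_k)\cdot\sum_{\iota,X^*}|a_\iota(X^*)|^2\cdot\sum_{\iota,Y^*}|b_\iota(Y^*)|^2.
\]
We open the squares and sum over $\iota$ first. By Lemma \ref{le:column} and its transpose,
\begin{align*}
\sum_{\iota,X^*}|a_\iota(X^*)|^2&\ll(A_1\cdots A_n)^{n-1}(\log T)\prod_k\max\{1,\lambda_j/\lambda_k\},\\
\sum_{\iota,Y^*}|b_\iota(Y^*)|^2&\ll r_j^{-1}(B_1\cdots B_n)^{n-1}(\log T)\prod_k\max\{1,\lambda_k/\lambda_j\}.
\end{align*}
Therefore $\mathcal B\ll T^{n^2-n}(r_1\cdots r_n)^{1/2}r_j^{-1}L_j^{1/2}\log T$. The geometric mean of these bounds over $j$ is
\[
\mathcal B\ll T^{n^2-n}(r_1\cdots r_n)^{(n-2)/(2n)}N(D)^{1/n}\log T.
\]
Finally, $\det D\asymp1$ gives $\max\{\lambda_k,\lambda_k^{-1}\}^n\ll L_k$. By Proposition \ref{prop:lattice}(1) we have $r_k\ll\rho(\xi)L_k$, so that $r_1\cdots r_n\ll\rho(\xi)^nN(D)^2$. Inserting this completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weyl}}
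Propositions \ref{prop:factor} and \ref{prop:bilinear} give
\[
S_w(\xi)\ll T^{n^2-n}\rho(\xi)^{(n-2)/2}(\log T)^2\sum_{D\in\cD}N(D)^{-1/n}.
\]
There are $O((m+1)^n)$ matrices $D\in\cD$ with $\lambda_n/\lambda_1=2^m$, and they satisfy $N(D)\geq2^m$. So the last sum converges. \qed

\section{Proof of Theorem \ref{thm:moments}}\label{sec:moments}
We first bound the mean square on the set where Theorem \ref{thm:weyl} is weak.

\begin{lemma}\label{le:meansquare}
For $1\leq K\ll T^{n/2}$ we have
\[
\int_{\rho(\xi)\geq1/K}|S_w(\xi)|^2\dd\xi\ll K^2T^{n^2-2n}\log T.
\]
\end{lemma}
\begin{proof}
Transposing $\xi$ amounts to replacing $w(x)$ by $w(x\tp)$. So by Proposition \ref{prop:lattice}(2) it suffices to integrate over the set where $\nu_1(\xi)\leq Q$, for some $Q\asymp K^{1/n}\ll T^{1/2}$. On this set there is $x\in\Z^n$ with $0<|x|\leq Q$ and $\|\xi x\|\leq Q/T$.

Let $F(\theta)=\sum_d\widehat F(d)e(d\theta)$ be the product of $n$ Fej\'er kernels of order $\lfloor T/(4Q)\rfloor$, where $d$ runs over integer rows. Then $F\geq0$ and $0\leq\widehat F\leq1$, and $F(\theta)\gg(T/Q)^n$ for $\|\theta\|\leq Q/T$. Since $d\xi x=\tr(\xi xd)$, the integral is
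\[
\ll\frac{Q^n}{T^n}\sum_{0<|x|\leq Q}\int_\TT|S_w(\xi)|^2F(\xi x)\dd\xi\leq\frac{Q^n}{T^n}\sum_{0<|x|\leq Q}\ \sum_{\substack{\gamma\in\Gamma,\ d\in\Z^n\\ \gamma+xd\in\Gamma}}\Bigl|w\Bigl(\frac\gamma T\Bigr)w\Bigl(\frac{\gamma+xd}T\Bigr)\Bigr|.
\]
By Lemma \ref{le:rankone} this is $O(Q^{2n}T^{n^2-2n}\log T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Fix $w$ with $w(x)=1$ for $|x|\leq1$. We split $\TT$ into $O(\log T)$ sets on which $1/K\leq\rho(\xi)\ll1/K$, where $1\leq K\ll T^{n/2}$. By Theorem \ref{thm:weyl} and Lemma \ref{le:meansquare}, the integral of $|S_w|^p$ over such a set is
\[
\ll T^{p(n^2-n)-n^2+\eps}K^{2-(p-2)(n-2)/2}.
\]
This proves the theorem for $S_w$. To pass to $S$, we use the identity
\begin{equation}\label{eq:dirichlet}
S(\xi)=\int_\TT S_w(\theta)E(\xi-\theta)\dd\theta,\qquad E(\theta):=\sum_{M\in\MM_n(\Z),\ |M|\leq T}e(\tr\theta M).
\end{equation}
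The function $E$ is a product of $n^2$ Dirichlet kernels, so $\int_\TT|E|\ll(\log T)^{n^2}$. Young's inequality completes the proof.
\end{proof}

The same identity gives a pointwise bound on the minor arcs.

\begin{lemma}\label{le:minor}
There is $\kappa_1=\kappa_1(n)>0$ such that $S(\xi)\ll T^{n^2-n+\eps}R^{-\kappa_1}$ for $1\leq R\leq T$ and $\xi\notin\fM(R)$.
\end{lemma}
\begin{proof}
We may assume that $R$ is large. Put $K=R^{1/(8n^2+4)}$. By Theorem \ref{thm:weyl}, the $\theta$ with $\rho(\theta)<1/K$ contribute $O(T^{n^2-n+\eps}K^{-1/2})$ to \eqref{eq:dirichlet}. By Proposition \ref{prop:lattice}(3) the other $\theta$ lie in $\fM(CK^2)$, which has measure $\ll K^{4n^2+2}T^{-n^2}=R^{1/2}T^{-n^2}$. For these we have $\|\xi-\theta\|\geq R/(2T)$, and so $E(\xi-\theta)\ll T^{n^2}/R$. Their contribution is $O(T^{n^2-n}R^{-1/2})$.
\end{proof}

\section{The major arcs}\label{sec:major}
In this section we evaluate $S$ near rational points of small order.

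\begin{proposition}\label{prop:major}
There is $\kappa_2=\kappa_2(n)>0$ such that, for $\alpha\in\MM_n(\Q/\Z)$ of order $q$ and for $\beta\in\MM_n(\R)$,
\[
S(\alpha+\beta/T)=T^{n^2-n}\Bigl(\fg(\alpha)\fv(\beta)+O\bigl(q^{n^2}(1+|\beta|)T^{-\kappa_2}\bigr)\Bigr).
\]
\end{proposition}

This follows from the usual derivation of counting from mixing \cite{DRS,EM,GN}, which we carry out with the uniformity that we need. Let $\Gamma(q)$ be the principal congruence subgroup, which has index $\#\SL_n(\Z/q\Z)$. We integrate with respect to $\mu_1$. For $n\geq3$, matrix coefficients decay uniformly over all unitary representations of $G$ without invariant vectors (see \cite{Oh}, and \cite[Section 3]{KS} for smooth vectors). Thus there are $\kappa_0\in(0,1)$ and an $L^2$-Sobolev norm $\mathcal S$ of fixed order such that
\begin{equation}\label{eq:mixing}
\int_{\Gamma(q)\backslash G}\Phi_1(h)\Phi_2(hg)\dd h=\frac{\int\Phi_1\int\Phi_2}{[\Gamma:\Gamma(q)]}+O\bigl(|g|^{-\kappa_0}\mathcal S(\Phi_1)\mathcal S(\Phi_2)\bigr)
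\end{equation}
uniformly in $q\geq1$, $g\in G$ and $\Phi_1,\Phi_2\in C_c^\infty(\Gamma(q)\backslash G)$.

\begin{lemma}\label{le:equidistribution}
There is $\kappa_2>0$ such that the following holds. Let $L\geq1$, and let $F$ be $L$-Lipschitz, bounded by $1$, and supported on $|x|\leq2$. Then, uniformly in $q\geq1$ and $\gamma_0\in\Gamma$,
\[
\sum_{\gamma\in\gamma_0\Gamma(q)}F(\gamma/T)=T^{n^2-n}\Bigl(\frac{\mu(F)}{[\Gamma:\Gamma(q)]}+O(LT^{-2\kappa_2})\Bigr).
\]
\end{lemma}
\begin{proof}
For small $\eta>0$ let $\psi\geq0$ be a smooth function on $G$ of integral $1$, supported within $\eta$ of the identity, with $\mathcal S(\psi)\ll\eta^{-O(1)}$. Up to an error $O(L\eta T^{n^2-n})$, the sum equals
\[
\sum_{\gamma\in\gamma_0\Gamma(q)}\int_G\int_G\psi(h)\psi(h')F(h^{-1}\gamma h'/T)\dd h\dd h'=\int_GF(g/T)\int_{\Gamma(q)\backslash G}\Phi_1(h)\Phi_2(hg)\dd h\dd g,
\]
where $\Phi_1(h)=\sum_{\gamma\in\Gamma(q)}\psi(\gamma h)$ and $\Phi_2(h)=\sum_{\gamma\in\gamma_0\Gamma(q)}\psi(\gamma^{-1}h)$. Both functions have integral $1$ and Sobolev norm $\ll\eta^{-O(1)}$. By \eqref{eq:mixing} and \eqref{eq:volume}, the right-hand side is
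\[
T^{n^2-n}\Bigl(\frac{\mu_{T^{-n}}(F)}{[\Gamma:\Gamma(q)]}+O(\eta^{-O(1)}T^{-\kappa_0})\Bigr).
\]
We apply \eqref{eq:holder} and take $\eta=T^{-c}$ with $c>0$ sufficiently small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:major}]
Put $\Delta=T^{-\kappa_2}$. The shell $1\leq|x|\leq1+\Delta$ has an $O(1/\Delta)$-Lipschitz majorant supported on $1-\Delta\leq|x|\leq1+2\Delta$. By \eqref{eq:volume} and Lemma \ref{le:equidistribution}, the shell has $\mu$-measure $O(\Delta)$ and contains $O(\Delta T^{n^2-n})$ points $\gamma/T$. So in both $S$ and $\fv$ we may replace the indicator function of $|x|\leq1$ by an $O(1/\Delta)$-Lipschitz function $\omega$ with values in $[0,1]$ that differs from it only on the shell. We then split the sum into classes modulo $q$ and apply Lemma \ref{le:equidistribution} to $F(x)=\omega(x)e(\tr\beta x)$.
\end{proof}

\section{Proof of Theorem \ref{thm:linear} and its corollaries}\label{sec:linear}
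\subsection{The asymptotic formula}
Put $\sigma=s(n^2-n)-n^2$ and $p=2n/(n-2)<s$. By orthogonality,
\begin{equation}\label{eq:circle}
\mathcal N(H,T)=\int_\TT e(-\tr\xi H)\prod_{i=1}^sS(c_i\xi)\dd\xi.
\end{equation}
The map $\xi\mapsto c_i\xi$ preserves the measure, and $\xi\notin\fM(R)$ implies $c_i\xi\notin\fM(R/|c_i|)$. So H\"older's inequality, Theorem \ref{thm:moments} and Lemma \ref{le:minor} give
\begin{equation}\label{eq:minorintegral}
\int_{\TT\setminus\fM(R)}\prod_{i=1}^s|S(c_i\xi)|\dd\xi\ll T^{\sigma+\eps}R^{-\kappa_1(s-p)}
\end{equation}
for $\max_i|c_i|\leq R\leq T$. Fix a sufficiently small $\eta>0$. For $R\leq T^\eta$ the boxes that make up $\fM(R)$ are disjoint, and Proposition \ref{prop:major} gives
\begin{equation}\label{eq:majorintegral}
\int_{\fM(R)}\prod_{i=1}^s|S(c_i\xi)|\dd\xi=T^\sigma\bigl(V(R)+O(T^{-\kappa_2/2})\bigr),
\end{equation}
where
\[
V(R):=\Bigl(\sum_{\operatorname{ord}\alpha\leq R}\ \prod_{i=1}^s|\fg(c_i\alpha)|\Bigr)\int_{|\beta|\leq R}\prod_{i=1}^s|\fv(c_i\beta)|\dd\beta.
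\]

The function $V$ does not depend on $T$. For large $R$ we take $T=(2R)^{1/\eta}$ and subtract the formulas \eqref{eq:majorintegral} for $2R$ and $R$. By \eqref{eq:minorintegral} with $\eps$ small, we obtain $V(2R)-V(R)\ll R^{-\kappa_3}$ for some $\kappa_3>0$. Hence $V(\infty)$ is finite and
\begin{equation}\label{eq:tail}
V(\infty)-V(R)\ll R^{-\kappa_3}.
\end{equation}
Both factors of $V(R)$ are positive and non-decreasing, so $\fS$ and $\fJ$ converge absolutely.

Now let $T$ be any large number and take $R=T^\eta$ in \eqref{eq:circle}. We bound the minor arcs by \eqref{eq:minorintegral}, apply Proposition \ref{prop:major} on the major arcs, and complete the sum over $\alpha$ and the integral over $\beta$ by \eqref{eq:tail}. Each error is $O(T^{\sigma-\delta})$ for some $\delta>0$, uniformly in $H$. This proves the asymptotic formula.

\subsection{The local factors}
By the Chinese remainder theorem we have $\fS(H)=\prod_\ell\fS_\ell(H)$ over the primes $\ell$, where $\fS_\ell$ is the part of the series in which the order of $\alpha$ is a power of $\ell$. By absolute convergence,
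\begin{equation}\label{eq:euler}
\sum_\ell\sup_H|\fS_\ell(H)-1|<\infty.
\end{equation}
Consider the map $\pi(a_1,\dots,a_s)=\sum_ic_ia_i$. By Fourier inversion, $\fS_\ell$ is the continuous density on $\MM_n(\Z_\ell)$ of the image under $\pi$ of the Haar probability measure on $\SL_n(\Z_\ell)^s$. Likewise, $\fJ$ is the continuous density of the image of $\mu^{\otimes s}$ restricted to $\max_i|a_i|\leq1$.

At a matrix $a$ of rank at least $n-1$, the level set of the determinant has the tangent hyperplane $\{x:\ \tr(\adj(a)x)=0\}$. So $\pi$ is a submersion at every point where all $a_i$ have rank at least $n-1$ and two of the $\adj(a_i)$ are not proportional. We call such points \emph{regular}. By the implicit function theorem, $\fS_\ell(H)>0$ if $H$ is the image of a regular point of $\SL_n(\Z_\ell)^s$. Similarly, $\fJ(h)>0$ if $h$ is the image of a regular point with $\det a_i=0$ and $|a_i|<1$ for all $i$. Assume now that all $c_i=\pm1$.

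\subsubsection*{The singular integral}
Let $|h|<2$. Consider the affine space of solutions of $\sum_ic_ia_i=h$ in which row number $\min\{i,3\}$ of $a_i$ vanishes for each $i$. Every row of $h$ can be shared between at least two of the $a_i$. Sharing it equally between two of them, we get a point of this space with all $|a_i|<1$. For the same reason, the other $n-1$ rows of any single $a_i$ can be prescribed freely. So all $a_i$ have rank $n-1$ on a dense subset of the space. At such points $\adj(a_1)$ is supported on the first column and $\adj(a_2)$ on the second, so the points are regular. Hence $\fJ(h)>0$.

\subsubsection*{The singular series}
We construct a regular point of $\Gamma^s$ above any $H\in\MM_n(\Z)$. First, every integer matrix is a difference of two elements of $\Gamma$ (compare \cite{Henriksen}). By the Smith normal form it suffices to check this for $\diag(h_1,\dots,h_n)$. Let $W\in\Gamma$ be the matrix of an $n$-cycle, with one sign changed if necessary. For diagonal $Z$ we have $\det(W+Z)=1+\det Z$. So $W+\diag(h_1,0,\dots,0)$ and $W-\diag(0,h_2,\dots,h_n)$ lie in $\Gamma$, and they have the required difference.

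Now put $\gamma_i=I$ for $i\geq4$, and write $c_1(H-\sum_{i\geq4}c_iI)=\gamma_1-\gamma$ with $\gamma_1,\gamma\in\Gamma$. Let $M$ be the companion matrix of $t^n+bt+b'$, with the integers $b,b'$ chosen so that $\det M=c_2^n$ and $\det(-c_1I-M)=c_3^n$. Then
\[
\gamma_2:=c_2M\gamma\qquad\text{and}\qquad\gamma_3:=c_3(-c_1I-M)\gamma
\]
lie in $\Gamma$, and $\sum_ic_i\gamma_i=H$. The matrices $\gamma_2$ and $\gamma_3$ are not proportional, because $M$ is not scalar. So the point is regular.

The same construction works for every $H\in\MM_n(\Z_\ell)$. Thus $\fS_\ell$ is positive on this compact set, and is therefore bounded below. Together with \eqref{eq:euler} this gives $\fS(H)\asymp1$ and completes the proof of Theorem \ref{thm:linear}. \qed

\subsection{Proof of Corollaries \ref{cor:three} and \ref{cor:homogeneous}}
For Corollary \ref{cor:three} take $T=\theta|H|$, and note that $\fJ$ is bounded below on the compact set $|h|=1/\theta<2$.

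For Corollary \ref{cor:homogeneous} take $H=0$. The positivity of the constant remains to be checked only for the coefficients $(1,1,-2)$. The argument for $\fJ(0)>0$ works for any non-zero coefficients. If $E_{12}$ is the matrix whose only non-zero entry is a $1$ in position $(1,2)$, then $(I+E_{12},I-E_{12},I)$ is a regular point above $0$. So $\fS(0)>0$ by \eqref{eq:euler}. Finally, the lower bound for $\#(\Gamma_T+\Gamma_T)$ follows from the count for $\gamma_1+\gamma_2=\gamma_3+\gamma_4$ by the Cauchy--Schwarz inequality, and the upper bound is trivial. \qed

\begin{thebibliography}{99}
\bibitem{Arala} N. Arala, J. R. Getz, J. Hou, C.-H. Hsu, H. Li and V. Y. Wang. A nonabelian circle method. arXiv:2407.11804.
\bibitem{Birch} B. J. Birch. Forms in many variables. \emph{Proc. Roy. Soc. London Ser. A}, 265:245--263, 1962.
\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes. Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus. \emph{J. Amer. Math. Soc.}, 24:231--280, 2011.
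\bibitem{BK1} J. Bourgain and A. Kontorovich. On representations of integers in thin subgroups of $\SL_2(\Z)$. \emph{Geom. Funct. Anal.}, 20:1144--1174, 2010.
\bibitem{BK2} J. Bourgain and A. Kontorovich. On Zaremba's conjecture. \emph{Ann. of Math.}, 180:137--196, 2014.
\bibitem{BKOSW} T. Browning, N. P. Kalinin, A. Ostafe, D. Schindler and L. Wurzinger. The divisor function for matrices. arXiv:2608.25078.
\bibitem{CasselsGN} J. W. S. Cassels. \emph{An introduction to the geometry of numbers}. Springer, 1959.
\bibitem{CasselsQF} J. W. S. Cassels. \emph{Rational quadratic forms}. Academic Press, 1978.
\bibitem{Davenport} H. Davenport. \emph{Analytic methods for Diophantine equations and Diophantine inequalities}. Second edition, Cambridge University Press, 2005.
\bibitem{DRS} W. Duke, Z. Rudnick and P. Sarnak. Density of integer points on affine homogeneous varieties. \emph{Duke Math. J.}, 71:143--179, 1993.
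\bibitem{EM} A. Eskin and C. McMullen. Mixing, counting, and equidistribution in Lie groups. \emph{Duke Math. J.}, 71:181--209, 1993.
\bibitem{GN} A. Gorodnik and A. Nevo. Counting lattice points. \emph{J. Reine Angew. Math.}, 663:127--176, 2012.
\bibitem{HOS} P. Habegger, A. Ostafe and I. E. Shparlinski. Integer matrices with a given characteristic polynomial and multiplicative dependence of matrices. arXiv:2203.03880.
\bibitem{HdS} W. He and N. de Saxc\'e. Linear random walks on the torus. \emph{Duke Math. J.}, 171:1061--1133, 2022.
\bibitem{Henriksen} M. Henriksen. Two classes of rings generated by their units. \emph{J. Algebra}, 31:182--193, 1974.
\bibitem{KS} A. Katok and R. J. Spatzier. First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity. \emph{Publ. Math. IH\'ES}, 79:131--156, 1994.
\bibitem{NS} A. Nevo and P. Sarnak. Prime and almost prime integral points on principal homogeneous spaces. \emph{Acta Math.}, 205:361--402, 2010.
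\bibitem{Oh} H. Oh. Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants. \emph{Duke Math. J.}, 113:133--192, 2002.
\bibitem{SX} I. E. Shparlinski and Y. Xiao. Arithmetic structure of $L_2$-norms of $\SL_2(\Z)$ matrices. arXiv:2609.21460.
\bibitem{Siegel} C. L. Siegel. A mean value theorem in geometry of numbers. \emph{Ann. of Math.}, 46:340--347, 1945.
\end{thebibliography}
\end{document}
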